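\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[defi]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
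\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}

\begin{document}

\title[Haagerup symmetry of the Moonshine VOA]{Haagerup symmetry of the Moonshine vertex operator algebra and an exotic subnet of the Monster conformal net}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Moonshine module has Haagerup symmetry. Its conformal net contains a subnet of index $(39+9\sqrt{13})/2$ whose representation category is the Drinfeld center of the Haagerup fusion category. This subnet has three holomorphic extensions, and each is again the Moonshine net. Hence both even parts of the Haagerup subfactor, and the third category Morita equivalent to them, occur as categories of topological defects of the Monster conformal field theory. The same categories act on the Leech lattice theory. We also determine the branching of the Moonshine module. The invertible defects in the Haagerup category are generated by a $3A$-element of the Monster, and the Griess algebra splits as $196884=6229+59921+2\cdot 65367$.
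\end{abstract}
\maketitle

\section{Introduction}

The automorphism group of the Moonshine vertex operator algebra (VOA) $V^\natural$ is the Monster $\M$ \cite{FLM}, and the structure of $\M$ is reflected in the subVOAs of $V^\natural$. For example, Chen, Lam and Shimakura \cite{CLS} realized $V^\natural$ as a $\Z_3$-orbifold and obtained two maximal $3$-local subgroups of $\M$ as stabilizers of subVOAs. The problem of recognizing $V^\natural$, which underlies that work, has now been solved in general by Dong, Jiang, Jing and Ren \cite{DJJR}.

The Monster, however, is only the invertible part of the symmetry of $V^\natural$. A subtheory of finite index need not consist of the fixed points of a group. In general it consists of the invariants of a fusion category of topological defects \cite{Bi}. Such defects of $V^\natural$ have been built from Ising vectors, parafermion algebras and related subVOAs; see \cite{LS,Vo}. These come from finite groups and from quantum groups at roots of unity. It is natural to ask whether $V^\natural$ has symmetries of any other kind.

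The standard examples of exotic fusion categories come from the Haagerup subfactor, of index $(5+\sqrt{13})/2$ \cite{AH}. Its two even parts $\cH_1,\cH_2$ and one further category $\cH_3$ make up a Morita equivalence class \cite{GS}. Evans and Gannon \cite{EG} proposed that their common Drinfeld center $\cZ$ is realized by a VOA of central charge $8$. Such a VOA was recently found inside the $E_8$ lattice VOA by Riesen \cite{Ri}, Huang \cite{Hu} and Jiao; see \cite{DJX,Ar1,Ar2}. It is built on an affine subalgebra, whereas $V^\natural$ has no weight one vectors. To our knowledge, no exotic symmetry of $V^\natural$ has been exhibited so far.

Let $\cA^\natural$ be the conformal net of $V^\natural$ \cite{KL,CKLW}. Our main result is the following.

\begin{thm}\label{Thm:main}
The net $\cA^\natural$ has a completely rational subnet $\cB$ of index $(39+9\sqrt{13})/2$ with the following properties.
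\begin{enumerate}[{\rm (1)}]
\item $\Rep\cB$ is braided equivalent to the Haagerup center $\cZ$.
\item $\cB$ has exactly three holomorphic extensions up to equivalence. Their defect categories are $\cH_1$, $\cH_2$ and $\cH_3$, and all three extensions are isomorphic to $\cA^\natural$.
\item $\cB$ contains a subnet of finite index with representation category $\cZ\boxtimes\cZ\boxtimes\cZ$. For all $i,j,k$, the category $\cH_i\boxtimes\cH_j\boxtimes\cH_k$ acts on $\cA^\natural$.
\end{enumerate}
\end{thm}

By \cite{CKLW}, $\cB$ is the net of a unitary full subVOA $W$ of $V^\natural$. The theorem says that the Monster theory has Haagerup symmetry, and that it is reproduced when the Haagerup subfactor is gauged. We obtain the same symmetry on the Leech lattice theory in Corollary \ref{Cor:Leech}.

Our second result locates this symmetry relative to the Monster. The simple objects of $\cZ$ are denoted by $\one,b,a,c_0,c_1,c_2$ and $d_n$ (see Section \ref{Sec:Hg}). Let $\chi_x$ be the trace of $q^{L(0)-1}$ on the sector $x$ of $\cB$. Let $J=j-744$.

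\begin{thm}\label{Thm:char}
One of the extensions $\cB\subset\cA^\natural$ decomposes as $\one\oplus b\oplus a\oplus a$. Its invertible defects form a group of order $3$ generated by a $3A$-element of $\M$. We have
\[
\chi_\one+\chi_b=\frac{J+2T_{3A}}{3},\qquad \chi_a=\frac{J-T_{3A}}{3},
\]
and $\chi_b-\chi_\one$ is the explicit modular function of level $13$ given by \eqref{Eq:G}. In particular,
\[
\chi_\one=q^{-1}+6229q+\cdots,\qquad \chi_b=59921q+\cdots,\qquad \chi_a=65367q+\cdots .
\]
\end{thm}

Thus the Griess algebra has a subalgebra $W_2$ of dimension $6229$ consisting of the Haagerup invariants.

\medskip

We now outline the proofs.

Let $U\subset V_{E_8}$ be the Haagerup VOA of Riesen and Huang. It contains currents $\fsl_2\oplus\fsl_2$ of levels $1$ and $39$. To pass from $V_{E_8}$ to $V^\natural$ we must remove all currents, using only automorphisms that preserve $U$. The diagonal $\fsl_2$ has Dynkin index $40$, and it acts on the Lie algebra $E_8$ with spins between $1$ and $5$. The icosahedral group $\Gamma\subset SO(3)$ has no invariants in these spins. Its diagonal orbifold on $V_{E_8}^{\otimes3}$ is $V^\natural$, which gives an embedding $(V_{E_8}^\Gamma)^{\otimes3}\subset V^\natural$. This subgroup of $E_8(\C)$ is the one studied by Borovik and Lusztig (see \cite{Lu}). We claim no originality for this orbifold step, but we prove the form of it that we need.

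Next we show that the Haagerup symmetry survives the orbifold. The category $\cZ$ has no non-trivial braided autoequivalences and no non-trivial invertible objects. Therefore the representation category of the $\Gamma$-fixed points of $U$ splits as $\cZ\boxtimes\cD$. The extension from $U^\Gamma$ to $V_{E_8}^\Gamma$ takes place in the first factor, and the extension from $(V_{E_8}^\Gamma)^{\otimes 3}$ to $V^\natural$ takes place in the second. Performing only the second extension produces $\cB$.

Finally, we embed $\cB$ in a holomorphic theory of central charge $32$, which shows that its characters are modular. The residue theorem gives one linear equation for the multiplicities of its light sectors. A single $SO(3)$-invariant vector in a $U$-module singles out one solution, and this determines the characters.

\medskip

We use three recent results as stated: the existence of $U$, whose proof involves exact computer calculations; the orbifold theorem for holomorphic VOAs; and the comparison of unitary VOAs with conformal nets. The calculations made here can be checked by hand. We prove that the net of $W$ is completely rational. We do not prove that the VOA $W$ is $C_2$-cofinite; see Remark \ref{Rem:C2}.

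\begin{center}
{\bf Notations}

\begin{small}
\begin{tabular}{ll}\\
$\cA_V$& the conformal net of a unitary VOA $V$.\\
$A_1,A_2,A_3$& the Lagrangian algebras in $\cZ$.\\
$\Delta$& the discriminant modular form $\eta^{24}$.\\
$e(x)$& $\exp(2\pi\sqrt{-1}x)$.\\
$\Fun(G)$& the regular algebra in $\Rep G$.\\
$\Gamma$& the icosahedral subgroup of $SO(3)$, of order $60$.\\
$\cH_1,\cH_2,\cH_3$& the Haagerup fusion categories.\\
$M_x$& the irreducible $U$-module labeled by $x\in\cZ$.\\
$T_g$& the McKay--Thompson series of $g\in\M$.\\
$U$& the Haagerup VOA of central charge $8$ with levels $1$ and $39$.\\
$V^G$& the subVOA of $G$-fixed points.\\
$\cZ$& the Drinfeld center of $\cH_3$.\\
\end{tabular}
\end{small}
\end{center}

\section{Preliminary}
This section collects the results on conformal nets, orbifolds and the Haagerup categories that will be used.

\subsection{Vertex operator algebras and conformal nets}\label{Sec:nets}
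A VOA is \emph{strongly rational} if it is simple, self-dual, rational, $C_2$-cofinite and of CFT-type. It is \emph{holomorphic} if, in addition, it is its only irreducible module. For unitary VOAs and their nets we follow \cite{CKLW}. If $V$ is strongly local, then $W\mapsto\cA_W$ is a bijection from the unitary subVOAs of $V$ to the covariant subnets of $\cA_V$. The automorphisms of $\cA_V$ are the unitary automorphisms of $V$, and the construction commutes with tensor products and with fixed points \cite[Sections 6--8]{CKLW}.

By an \emph{algebra} in a braided category we mean a connected \'etale algebra \cite{DMNO}. In a unitary category such an algebra is a Q-system \cite{CGGH}. By an \emph{extension} of a net we mean an irreducible local extension of finite index. Let $\cN$ be a completely rational net. We use the following standard facts \cite{KLM,BKL,Bi,Xu,Mu05}.
\begin{enumerate}[(N1)]
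\item $\Rep\cN$ is modular. Extensions and finite index subnets of $\cN$ are completely rational.
\item Extensions of $\cN$ correspond to algebras $A$ in $\Rep\cN$. The index is $\dim A$, and intermediate nets correspond to subalgebras. The automorphisms of the extension that fix $\cN$ pointwise form a finite group $\Aut(A)$, which acts faithfully on the algebra $A$.
\item The representation category of the extension is the category of local $A$-modules. An algebra in this category is the same as an algebra in $\Rep\cN$ containing $A$. The extension is holomorphic if and only if $A$ is Lagrangian.
\item Let a finite group $G$ act faithfully on $\cN$. Then $\Rep\cN^G$ contains $\Rep G$, and $\cN$ is the extension defined by $\Fun(G)$, with $G$ acting by translations. The centralizer of $\Rep G$ is the equivariantization $(\Rep\cN)^G$.
\end{enumerate}

\begin{defi}
Let $\cN\subset\cM$ be a holomorphic extension with algebra $A$. Its \emph{defect category} is the fusion category of all $A$-modules in $\Rep\cN$. A fusion category \emph{acts on} $\cM$ if it is the defect category of such an inclusion.
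\end{defi}

The objects of the defect category are the solitons of $\cM$ obtained from $\cN$ by $\alpha$-induction. In physical terms, they are the topological defect lines commuting with $\cN$. The center of the defect category is $\Rep\cN$; see \cite{Bi}.

\begin{thm}[\cite{OAI}, together with \cite{Gu}]\label{Thm:compare}
Let $V$ be a unitary strongly rational VOA. Then $V$ generates a completely rational net $\cA_V$. Every $V$-module is unitarizable, and completion gives a braided equivalence $\Rep V\simeq\Rep\cA_V$. The simple conformal extensions $X$ of $V$ of CFT-type are unitary, and $X\mapsto\cA_X$ identifies them with the extensions of $\cA_V$.
\end{thm}

Such an extension $X$ is strongly rational and corresponds to an algebra in $\Rep V$ \cite{HKL}.

\subsection{Orbifolds of holomorphic VOAs}
The next theorem is stated, with references to its proof, in \cite[Proposition 4.2 and (4.3)]{CDLR}.

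\begin{thm}\label{Thm:orb}
Let $E$ be a holomorphic VOA and $G$ a finite group of automorphisms of $E$. Then $E^G$ is strongly rational, and $\Rep E^G\simeq Z(\Vect_G^\alpha)$ for a class $\alpha\in H^3(G,\C^\times)$. The simple objects supported on the conjugacy class of $g$ are the irreducible $E^G$-submodules of the irreducible $g$-twisted module $E(g)$. The class attached to a subgroup is the restriction of $\alpha$.
\end{thm}

If $g$ has prime order $p$, then comparing twists shows that $\alpha$ vanishes on $\langle g\rangle$ exactly when the weights of $E(g)$ lie in $\frac1p\Z$.

\begin{thm}[{\cite[Theorem A.1]{ALY}}]\label{Thm:ALY}
Let $X$ be a holomorphic VOA of central charge $24$ with $X_1=0$. If $X$ contains two orthogonal Ising vectors, then $X\cong V^\natural$.
\end{thm}

By \cite{DJJR} the last hypothesis is redundant, but it is easy to verify in our case.

\subsection{The Haagerup categories and the Haagerup VOA}\label{Sec:Hg}
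Grossman and Snyder \cite{GS} proved that $\cH_3$ has exactly three indecomposable module categories, with duals $\cH_1,\cH_2,\cH_3$, and that its Brauer--Picard group is trivial. By \cite{DMNO,ENO}, this has two consequences.
\begin{itemize}
\item $\cZ$ has exactly three Lagrangian algebras $A_1,A_2,A_3$, and the category of $A_i$-modules is $\cH_i$. We have $\dim A_i=(39+9\sqrt{13})/2<36$.
\item Every braided autoequivalence of $\cZ$ is isomorphic to the identity.
\end{itemize}
The Haagerup standard invariant is determined by its principal graphs \cite{AH}, so it is isomorphic to its opposite. Hence $\cZ^{\rm rev}\simeq\cZ$.

The modular data of $\cZ$ are given in \cite{Iz,EG}. There are twelve simple objects, and only $\one$ is invertible. The objects $\one,b,a,c_0$ have twist $1$, and $c_1,c_2$ have twists $e(1/3),e(2/3)$. The remaining six have twists $e(n/13)$, where $n$ runs over the quadratic non-residues $2,5,6,7,8,11$ modulo $13$. We call them $d_n$. The matrix $S$ is real and symmetric.

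We need two consequences of the explicit form of $S$. Let $(\chi_x)$ be functions with $\chi_x(-1/\tau)=\sum_yS_{xy}\chi_y(\tau)$. Then
\begin{equation}\label{Eq:S3}
(\chi_\one+\chi_b-\chi_a)(-1/\tau)=(\chi_{c_0}+\chi_{c_1}+\chi_{c_2})(\tau).
\end{equation}
Put $f_0=\chi_b-\chi_\one$. For $j\in\F_{13}^\times$ put $f_j=\chi_{d_n}$, where $n\equiv6j^2\pmod{13}$. Then
\begin{equation}\label{Eq:S13}
f_j(-1/\tau)=-\frac1{\sqrt{13}}\sum_{l\in\F_{13}}e(jl/13)f_l(\tau).
\end{equation}

\begin{thm}[\cite{Ri,Hu}; see also \cite{DJX,Ar1}]\label{Thm:U}
There is a unitary strongly rational full subVOA $U$ of $V_{E_6\oplus A_2}$ such that $\Rep U\simeq\cZ$ and $U_1\cong\fsl_2\oplus\fsl_2$, with levels $1$ and $39$.
\end{thm}

As $U$-modules, $V_{E_6\oplus A_2}=U\oplus M_b$. One of its extensions to $V_{E_8}$ is $U\oplus M_b\oplus M_a\oplus M_a$, where the two copies of $M_a$ are the two non-trivial cosets \cite[Section 2]{Ar2}. The characters of $U$ form the vector of Evans and Gannon with six currents \cite{EG,Ar1}. In particular,
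\begin{equation}\label{Eq:EG}
\begin{gathered}
\dim U_1=6,\quad\dim U_2=120,\quad \dim(M_b)_1=80,\quad\dim(M_b)_2=1250,\\
\dim(M_{d_n})_{n/13}=0,\ 5,\ 7,\ 13,\ 14,\ 42\quad\text{for } n=2,\ 5,\ 6,\ 7,\ 8,\ 11.
\end{gathered}
\end{equation}

\section{An icosahedral group acting on $V_{E_8}$}
In this section we embed the cube of $V_{E_8}^\Gamma$ in $V^\natural$.

\subsection{The subalgebra of index $40$}
Up to conjugacy, the Lie algebra $E_8$ has exactly one subalgebra $\fsl_2$ of Dynkin index $40$ \cite{Dy}. It belongs to the nilpotent orbit $E_8(a_7)$. We write $[s]$ for the irreducible $\fsl_2$-module of spin $s$.

\begin{lem}\label{Lem:E8}
Let $\mathfrak{s}\cong\fsl_2$ be a subalgebra of $(V_{E_8})_1$ of level $40$. Then the group it generates acts on $V_{E_8}$ through $PSL_2(\C)$, and the icosahedral subgroup $\Gamma$ has the following properties.
\begin{enumerate}[{\rm (1)}]
\item $(V_{E_8}^\Gamma)_1=0$.
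\item $V_{E_8}^\Gamma$ contains an Ising vector.
\item If $g\in\Gamma$ has order $2$, $3$ or $5$, then $V_{E_8}(g)$ has lowest weight $1/2$, $4/9$ or $2/5$, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
The orthogonal module $R=[3]\oplus[2]\oplus[1]\oplus[0]$ gives inclusions $\fsl_2\subset\fso_{15}\subset\fso_{16}\subset E_8$. In the usual coordinates on the $E_8$ lattice, the coroot of this $\fsl_2$ is $2\varpi$, where
\[
\varpi=(3,2,2,1,1,1,0,0).
\]
Its index is $2|\varpi|^2=40$, so we may take it to be $\mathfrak s$. Restricting $E_8=\Lambda^2R\oplus(\text{half spin module})$ gives
\[
E_8\cong\Lambda^2R\ \oplus\ \big(([3]\oplus[0])\otimes([2]\oplus[1])\big)^{\oplus2}.
\]
Only the spins $1,\dots,5$ occur. Hence the center of $SL_2(\C)$ acts trivially. The smallest positive spin containing a $\Gamma$-invariant is $6$, which proves (1).

The difference of the Sugawara vectors of $\fso_{16}$ and $\fso_{15}$ at level $1$ is an Ising vector. It commutes with $\mathfrak s$, which proves (2).

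An element of order $p$ is conjugate in $PSL_2(\C)$ to $\exp(2\pi\sqrt{-1}k\varpi/p)$, where $k=1$, or $k=2$ and $p=5$. The lowest weight of its twisted module is $|v|^2/2p^2$, where $v$ is a shortest vector in $k\varpi+pE_8$. A vector $v$ is shortest in its class if $|\langle v,\beta\rangle|\le p$ for all roots $\beta$, because these inequalities define the Voronoi cell of $pE_8$. The following representatives satisfy them.
\[
\begin{array}{c|c|c}
(p,k)&v&|v|^2\\ \hline
(2,1)&(1,0,0,-1,1,1,0,0)&4\\
(3,1)&(0,-1,2,1,1,1,0,0)&8\\
(5,1)&(3,2,2,1,1,1,0,0)&20\\
(5,2)&\frac12(-3,3,3,-1,-1,-1,-5,5)&20
\end{array}
\]
This proves (3).
\end{proof}

\subsection{The diagonal orbifold}
Let $E=E^{(1)}\otimes E^{(2)}\otimes E^{(3)}$, where each $E^{(i)}\cong V_{E_8}$ carries an action of $\Gamma$ as in Lemma \ref{Lem:E8}. We write $E^\Gamma$ for the fixed points of the diagonal action. Call an extension $X$ of $E^\Gamma$ \emph{transverse} if no irreducible $E^\Gamma$-submodule of $E$ occurs in $X/E^\Gamma$.

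\begin{prop}\label{Prop:orb}
The VOA $E^\Gamma$ has a transverse holomorphic extension. Every such extension is isomorphic to $V^\natural$.
\end{prop}

\begin{proof}
By Lemma \ref{Lem:E8} (3), the lowest weight of $E(g)$ is $3/2$, $4/3$ or $6/5$ for $g$ of order $2$, $3$ or $5$. So the class $\alpha$ of Theorem \ref{Thm:orb} vanishes on every cyclic subgroup of $\Gamma$.

The Sylow $3$- and $5$-subgroups of $\Gamma$ are cyclic, and a Sylow $2$-subgroup is $\Z_2^2$. The group $H^3(\Z_2^2,\C^\times)=H^4(\Z_2^2,\Z)$ embeds in mod $2$ cohomology as the space of squares of quadratic forms on $\F_2^2$. A quadratic form vanishing at all three non-zero points is zero. Hence $\alpha$ vanishes on every Sylow subgroup, and so $\alpha=0$.

The group algebra $\C[\Gamma]$, with its grading and the conjugation action, is a Lagrangian algebra in $Z(\Vect_\Gamma)$. Its component of degree $1$ is the unit object. It therefore defines a transverse holomorphic extension.

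Let $X$ be any such extension. Then $X$ is the sum of $E^\Gamma$ and of submodules of the $E(g)$ with $g\ne1$. The first has no weight one vectors by Lemma \ref{Lem:E8} (1), and the others have weights greater than $1$. Thus $X_1=0$. By Lemma \ref{Lem:E8} (2), two different tensor factors supply orthogonal Ising vectors in $X$. Theorem \ref{Thm:ALY} gives $X\cong V^\natural$.
\end{proof}

\section{The Haagerup subnet of the Moonshine net}
In this section we prove Theorem \ref{Thm:main}.

\subsection{The $\Gamma$-fixed points of $U$}
Let $\mathfrak s$ be the diagonal $\fsl_2$ in $U_1$, chosen compatibly with the compact real form. Its level is $1+39=40$. The corresponding group $SU(2)$ acts on every $U$-module, and it acts by unitary automorphisms on every unitary extension of $U$.

Let $V_i$ be the extension of $U$ defined by $A_i$. It is holomorphic of central charge $8$, so $V_i\cong V_{E_8}$ by \cite{DM}. Thus Lemma \ref{Lem:E8} applies to each $V_i$. In particular, $-1\in SU(2)$ acts trivially on $U$, and so it acts on each $M_x$ by a sign. These signs are compatible with fusion. A modular category without non-trivial invertible objects has trivial universal grading, so all the signs are $+1$. Hence $SO(3)$, and with it $\Gamma$, acts on all $U$-modules.

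Set $\cN=\cA_U^\Gamma$. We identify $\Rep\cA_U$ with $\cZ$ by Theorem \ref{Thm:compare}.

\begin{prop}\label{Prop:split}
There is a braided equivalence $\Rep\cN\simeq\cZ\boxtimes\cD$, where $\cD$ is a modular category containing $\Rep\Gamma$, with the following property.

Let $\cK$ be a completely rational net, and let $\cM$ be the extension of $\cA_U\otimes\cK$ defined by an algebra $A$ in $\cZ\boxtimes\Rep\cK$. Suppose that the action of $\Gamma$ on the first factor extends to $\cM$, and that $\Aut(A)$ has no subgroup isomorphic to $\Gamma$. Then, as extensions of $\cN\otimes\cK$, the nets $\cM$ and $\cM^\Gamma$ are defined by $A\boxtimes\Fun(\Gamma)$ and $A\boxtimes\one$, respectively. The group $\Gamma$ acts on $\cM$ by translations on $\Fun(\Gamma)$.
\end{prop}

\begin{proof}
By (N4), the centralizer of $\Rep\Gamma$ in $\Rep\cN$ is $\cZ^\Gamma$, for an action of $\Gamma$ on $\cZ$ by braided autoequivalences. Each of these is isomorphic to the identity functor. The isomorphism is unique, because the monoidal automorphisms of the identity functor are the characters of the universal grading group. So the action is isomorphic to the trivial one, and $\cZ^\Gamma\simeq\cZ\boxtimes\Rep\Gamma$.

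In particular, $\cZ$ is a modular subcategory of $\Rep\cN$. By M\"uger's theorem \cite{Mu03}, $\Rep\cN\simeq\cZ\boxtimes\cD$, where $\cD\supset\Rep\Gamma$ is the centralizer of $\cZ$. By construction, the identification of $\cZ=\Rep\cA_U$ with the local $\Fun(\Gamma)$-modules is the functor $x\mapsto x\boxtimes\Fun(\Gamma)$ (cf.\ \cite{DGNO}). By (N3), the algebra of $\cM$ over $\cN\otimes\cK$ is therefore $A\boxtimes\Fun(\Gamma)$.

Translation on $\Fun(\Gamma)$ defines an action $\beta$ of $\Gamma$ on $\cM$. It extends the action on $\cA_U\otimes\cK$, and it commutes with $\Aut(A)$, which acts on the other factor. Let $\gamma$ be the given action on $\cM$. Then $\gamma_g\beta_g^{-1}$ fixes $\cA_U\otimes\cK$ pointwise, so it lies in $\Aut(A)$. Since $\beta$ commutes with $\Aut(A)$, the map $g\mapsto\gamma_g\beta_g^{-1}$ is a homomorphism. It is trivial because $\Gamma$ is simple and does not embed in $\Aut(A)$. Thus $\gamma=\beta$, and $\cM^\Gamma$ is defined by $A\boxtimes\one$.
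\end{proof}

The proposition applies to $\cM=\cA_{V_i}$ with $\cK$ trivial. Indeed, the fixed net of $\Aut(A_i)$ is an intermediate net, so $|\Aut(A_i)|\le\dim A_i<60$. Hence $\cA_{V_i}^\Gamma$ is defined by $A_i\boxtimes\one$. Since $A_i$ is Lagrangian, we obtain
\begin{equation}\label{Eq:D}
\Rep\cA_{V_i}^\Gamma\simeq\cD\qquad(i=1,2,3).
\end{equation}
Under this equivalence, $\cA_{V_i}$ corresponds to the same algebra $\Fun(\Gamma)\in\cD$ for all $i$.

\subsection{Construction of the subnet}
\begin{proof}[Proof of Theorem \ref{Thm:main}]
For a triple $t=(i,j,k)$, set
\[
E_t=V_i\otimes V_j\otimes V_k,\qquad P_t=V_i^\Gamma\otimes V_j^\Gamma\otimes V_k^\Gamma,\qquad A_t=A_i\boxtimes A_j\boxtimes A_k.
\]
The VOA $P_t$ is unitary, and it is strongly rational by Theorem \ref{Thm:orb}. Its net is the extension of $\cN^{\otimes3}$ defined by the algebra $A_t\boxtimes\one$ in $\cZ^{\boxtimes3}\boxtimes\cD^{\boxtimes3}$. By Theorem \ref{Thm:compare} and \eqref{Eq:D}, we have $\Rep P_t\simeq\cD^{\boxtimes3}$.

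The irreducible $P_t$-modules occurring in $E_t$ are the simple objects of $\Rep(\Gamma^3)\subset\cD^{\boxtimes3}$. The diagonal fixed-point VOA $E_t^\Gamma$ corresponds to the subalgebra $B_0$ of $\Fun(\Gamma^3)$ fixed by diagonal translations. Neither $\Rep(\Gamma^3)$ nor $B_0$ depends on $t$.

Let $B$ be a Lagrangian algebra in $\cD^{\boxtimes3}$ containing $B_0$. For every $t$ it defines a holomorphic extension $X_t$ of $E_t^\Gamma$. Apply Theorem \ref{Thm:orb} to the group $\Gamma^3$ acting on $E_t$. It shows that a twisted module $E_t(g)$ with $g\neq1$ has no $P_t$-submodule in $\Rep(\Gamma^3)$. Therefore $X_t$ is transverse if and only if $B/B_0$ has no simple summand in $\Rep(\Gamma^3)$. This condition is independent of $t$.

By the first part of Proposition \ref{Prop:orb}, applied to one triple, we can choose $B$ satisfying this condition. By the second part, $X_t\cong V^\natural$ for every $t$. Since $X_t$ is unitary and the unitary structure of $V^\natural$ is unique \cite{CKLW}, we get $\cA_{X_t}\cong\cA^\natural$. By (N3), the net $\cA_{X_t}$ is the extension of $\cN^{\otimes3}$ defined by $A_t\boxtimes B$.

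Now define
\[
\cB'\ \text{ by }\ (\one\boxtimes\one\boxtimes\one)\boxtimes B,\qquad\quad
\cB\ \text{ by }\ (\one\boxtimes A_1\boxtimes A_1)\boxtimes B .
\]
Both nets are completely rational, and $\cB'\subset\cB$. Since $B$ and $A_1$ are Lagrangian, (N3) gives $\Rep\cB'\simeq\cZ^{\boxtimes3}$ and $\Rep\cB\simeq\cZ$.

The holomorphic extensions of $\cB$ correspond to $A_1,A_2,A_3$. The extension defined by $A_i$ is $\cA_{X_{(i,1,1)}}\cong\cA^\natural$. It has index $\dim A_i$ and defect category $\cH_i$. This proves (1) and (2). In the same way, the extension of $\cB'$ defined by $A_t$ is $\cA_{X_t}\cong\cA^\natural$, with defect category $\cH_i\boxtimes\cH_j\boxtimes\cH_k$. This proves (3).
\end{proof}

The argument transports the symmetry to any holomorphic theory containing $V_{E_8}^\Gamma$ as a factor of a rational subtheory.

\begin{cor}\label{Cor:Leech}
Let $\cK$ be a completely rational net. Then $\cH_1$, $\cH_2$ and $\cH_3$ act on every holomorphic extension of $\cA_{V_{E_8}}^\Gamma\otimes\cK$. In particular, they act on the net of the Leech lattice VOA $V_\Lambda$.
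\end{cor}

\begin{proof}
Fix $i$ and identify $V_{E_8}$ with $V_i$, compatibly with the unitary action of $\Gamma$. Over $\cN\otimes\cK$, the extension is defined by $A_i\boxtimes B$ for a Lagrangian algebra $B$ in $\cD\boxtimes\Rep\cK$. The subalgebra $\one\boxtimes B$ defines a subnet with defect category $\cH_i$.

Set $P=V_{E_8}^\Gamma$, so that $P^{\otimes3}\subset V^\natural$. Take Ising vectors in the second and third factors, and let $\sigma$ be the product of their Miyamoto involutions. The orbifold of $V^\natural$ by $\sigma$ is $V_\Lambda$; see \cite[Appendix A]{ALY} or \cite[Section 2.5]{DJJR}. Since $\sigma$ fixes the first factor pointwise, $V_\Lambda$ is an extension of $P\otimes(P\otimes P)^\sigma$. The second factor is unitary, and it is strongly rational by \cite{CM}. By Theorem \ref{Thm:compare}, the first assertion applies.
\end{proof}

\begin{rmk}\label{Rem:C2}
The subVOA $W\subset V^\natural$ with $\cA_W=\cB$ is a simple extension of $U^\Gamma\otimes P\otimes P$. Hence strong rationality of the finite orbifold $U^\Gamma$ implies that $W$ is strongly rational with $\Rep W\simeq\cZ$. We have used the orbifold theorem for non-solvable groups only for holomorphic VOAs, and nothing in this article depends on this implication.
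\end{rmk}

\section{Branching of the Moonshine module}
In this section we prove Theorem \ref{Thm:char}. Recall that $\chi_x$ is the character of the sector $x$ of $\cB$.

\subsection{Modularity of the characters}
\begin{prop}\label{Prop:mod}
The $\chi_x$ converge on the upper half plane and satisfy $\chi_x(-1/\tau)=\sum_yS_{xy}\chi_y(\tau)$. Moreover, for every $h$, the weight $h$ space of the sector $x$ has dimension at least $\dim(M_x^\Gamma)_h$.
\end{prop}

\begin{proof}
Let $U'$ be a second copy of $U$, and identify $\Rep U'$ with $\cZ^{\rm rev}$. The canonical Lagrangian algebra $L$ in $\cZ\boxtimes\cZ^{\rm rev}$ defines a holomorphic VOA
\[
H=\bigoplus_xM_x\otimes M'_x
\]
of central charge $16$. The group $\Gamma$ acts on $H$ through the first factor. Since $L$ is multiplicity free, $\Aut(L)$ is abelian. By Proposition \ref{Prop:split}, the net $\cA_H^\Gamma$ is the extension of $\cN\otimes\cA_{U'}$ defined by $L\boxtimes\one$.

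The algebra $L$ also defines a holomorphic extension $\cM$ of $\cB\otimes\cA_{U'}$. By the construction of $\cB$, the net $\cM$ is an extension of the net of $H^\Gamma\otimes V_1^\Gamma\otimes V_1^\Gamma$. This VOA is strongly rational by Theorem \ref{Thm:orb}. Hence $\cM=\cA_Y$ for a holomorphic VOA $Y$ of central charge $32$, by Theorem \ref{Thm:compare}.

As a $U'$-module, $Y=\bigoplus_xN_x\otimes M'_x$, where $N_x$ has graded dimension $\chi_x$. Convergence follows from that of the character of $Y$. Since $H^\Gamma\subset Y$, we have $M_x^\Gamma\subset N_x$. This proves the last assertion.

The transformation law is the usual one for branching functions; we follow the argument in \cite[Section 2.5]{DJJR}. For $u\in U'$, the trace functions of Zhu \cite{Zh} satisfy
\[
Z_Y(u,\tau)=\sum_xZ_{M'_x}(u,\tau)\chi_x(\tau).
\]
Apply Zhu's theorem to $Y$ and to $U'$. Since $S$ is real, this gives
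\[
\sum_yZ_{M'_y}(u,\tau)\Big(\sum_xS_{xy}\chi_x(-1/\tau)-\chi_y(\tau)\Big)=0\qquad(u\in U').
\]
The Zhu algebra of $U'$ is semisimple. So for each $x$ there is $u_x\in U'$ whose zero mode is the identity on the top level of $M'_x$ and zero on the other top levels. The matrix $(Z_{M'_y}(u_x,\tau))$ is invertible when $\operatorname{Im}\tau$ is large. Hence all the brackets vanish. As $S$ is symmetric and $S^2=1$, the result follows.
\end{proof}

\subsection{Modular forms of level $13$}
By a \emph{form of weight $k$} we mean a vector $(f_j)_{j\in\F_{13}}$ of holomorphic functions on the upper half plane, meromorphic at the cusp, such that $f_{-j}=f_j$,
\[
f_j(\tau+1)=e(6j^2/13)f_j(\tau),\qquad f_j(-1/\tau)=-\frac{\tau^k}{\sqrt{13}}\sum_le(jl/13)f_l(\tau).
\]
We write $f(n)$ for the coefficient of $q^{n/13}$ in a component $f_j$ with $6j^2\equiv n\pmod{13}$.

Since $5^2\equiv-1\pmod{13}$, the sum $\sum_jf_jg_{5j}$ is a scalar modular form of level one for any two forms $f,g$. If their weights add up to $2$, then its constant term vanishes by the residue theorem. That is,
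\begin{equation}\label{Eq:res}
\sum_{13\mid n}f(n)g(-n)+2\sum_{13\nmid n}f(n)g(-n)=0 .
\end{equation}

We start from two forms that are holomorphic at the cusp. The first is the Eisenstein series $\theta$ of weight $2$ \cite{BB}. It has $\theta(0)=1$, and for $n>0$
\[
\sum_{d\mid n}d\left(\Big(\frac{n/d}{13}\Big)-\Big(\frac d{13}\Big)\right)=
\begin{cases}\theta(n)&\text{if }13\mid n,\\ 2\theta(n)&\text{if $n$ is a non-residue.}\end{cases}
\]
The second is $F=\eta^8f^U$, of weight $4$. Here $f^U$ is built from the characters of $U$ as in \eqref{Eq:S13}. Its first coefficients follow from \eqref{Eq:EG}.

Let $E_4,E_6$ be the Eisenstein series of level one, and let $D=q\frac{d}{dq}-\frac k{12}E_2$ be the Serre derivative in weight $k$. Define forms $w_0,w_2,w_5,w_6$ of weight $8$ by the invertible linear system
\begin{align*}
E_6\theta&=w_0+w_2+4w_5+4w_6,& 78E_4D\theta&=-13w_0-w_2+68w_5+92w_6,\\
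E_4F&=-w_0+5w_5+7w_6,& 1014D^2F&=-169w_0-30w_5-35w_6 .
\end{align*}
Define forms $v_7,v_8,v_{11}$ of weight $12$ by the invertible system
\begin{align*}
3042D^2w_2-1060E_4w_2&=945v_7-4104v_8-45279v_{11},\\
3042D^2w_5-385E_4w_5&=-270v_7+702v_8-4536v_{11},\\
3042D^2w_6-232E_4w_6&=-117v_7-594v_8+2025v_{11}.
\end{align*}
Substitution gives the following coefficients.
\[
\begin{array}{c|rrrrrrrrr}
n&0&2&5&6&7&8&11&13&26\\ \hline
\theta&1&1&4&4&6&5&10&12&14\\
F&-1&0&5&7&13&14&42&82&518\\ \hline
w_0&1&0&0&0&-1&-3&-45&-154&-16920\\
w_2&0&1&0&0&-1&4&43&-130&-6266\\
w_5&0&0&1&0&1&-2&12&-26&-104\\
w_6&0&0&0&1&1&3&-9&-26&234\\ \hline
v_7&0&0&0&0&1&0&0&-8&-1392\\
v_8&0&0&0&0&0&1&0&-8&-508\\
v_{11}&0&0&0&0&0&0&1&-2&16
\end{array}
\]

\subsection{Two invariant vectors}
The top levels of the $U$-modules are determined in \cite{Ar1} by trace relations. We derive the small part that we need by the same method.

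\begin{lem}\label{Lem:inv}
The spaces $(M_{d_8})_{8/13}$ and $(M_{c_2})_{2/3}$ contain non-zero $SO(3)$-invariant vectors.
\end{lem}

\begin{proof}
Let $h$ be the coroot of $\mathfrak s$, so that $\langle h,h\rangle=80$. The trace of $h^2$ on $[s]$ is $0,8,40,112,240,440$ for $s=0,\dots,5$. For a non-residue $n<13$, let $I(n)$ be the trace of $h^2$ on $(M_{d_n})_{n/13}$. Let $I(13)$ be the trace on $(M_b)_1$ minus the trace on $U_1$.

Inserting $e(zh)$ into the traces turns $F$ into a function of $(\tau,z)$. By \cite{Mi}, it has the modular transformation law of a Jacobi form of weight $4$ and index $40$. Its second Taylor coefficient gives a form $y$ of weight $6$ \cite[Section 3]{EZ}, with $y(0)=0$ and
\[
y(n)=I(n)-\frac{20n}{13}F(n)\qquad(0<n\le13).
\]
We have $y(2)=0$ because $(M_{d_2})_{2/13}=0$. Apply \eqref{Eq:res} to $y$ and $w_0/\Delta$, and then to $y$ and $w_5/\Delta$. We obtain $y(13)=6y(5)+2y(6)$ and $y(8)=2y(5)-y(6)$. Equivalently,
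\begin{equation}\label{Eq:I}
I(13)=6I(5)+2I(6)+1280,\qquad I(8)=2I(5)-I(6)+160 .
\end{equation}

Write $h=h_1+h_2$ according to $U_1\oplus(M_b)_1=A_2\oplus E_6$. Put $m=\langle h_1,h_1\rangle$. An $\fsl_2$ in $A_2$ has index at most $4$, so $m\le8$. The dual Coxeter numbers of $A_2$ and $E_6$ are $3$ and $12$, and the trace of $h^2$ on $U_1$ is $16$. Hence
\[
I(13)=6m+24(80-m)-32\ge1744 .
\]
On the other hand, the dimensions in \eqref{Eq:EG} give $I(5)\le40$ and $I(6)\le112$. By \eqref{Eq:I}, all these inequalities are equalities. Thus $m=8$ and $I(8)=128$.

Let $k_s$ be the multiplicity of $[s]$ in the $14$-dimensional space $(M_{d_8})_{8/13}$. Only integer spins $s\le3$ can occur. If $k_0=0$, then
\[
3k_1+5k_2+7k_3=14,\qquad k_1+5k_2+14k_3=16,
\]
and this has no solution in non-negative integers.

The $V_{E_6\oplus A_2}$-module whose top level is the $27$-dimensional $E_6$-module has weights in $2/3+\Z$. So it is a sum of copies of $M_{c_2}$. The trace of $h^2$ on its top level is $6\langle h_2,h_2\rangle=432$. If this top level had no invariant vector, its multiplicities would satisfy
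\[
3k_1+5k_2+7k_3+9k_4=27,\qquad k_1+5k_2+14k_3+30k_4=54 .
\]
Here $k_4\le1$. For $k_4=0$, subtraction gives $7k_3=27+2k_1$, so $k_3\geq5$. For $k_4=1$, it gives $7k_3=6+2k_1$, so $k_3\ge2$. In both cases the second equation fails.
\end{proof}

\subsection{The decomposition of $V^\natural$}
\begin{proof}[Proof of Theorem \ref{Thm:char}]
Let $A=\one\oplus b\oplus a\oplus a$ be the Lagrangian algebra from Section \ref{Sec:Hg}. By Theorem \ref{Thm:main}, it extends $\cB$ to $\cA^\natural$. Hence $\chi_\one+\chi_b+2\chi_a=J$.

The grading of $V_{E_8}$ by $E_8/(E_6\oplus A_2)$ gives an automorphism of $A$ of order $3$. It fixes $\one\oplus b$ and has eigenvalues $e(\pm1/3)$ on the two copies of $a$. It therefore defines an element $g\in\Aut\cA^\natural=\M$ with
\[
T_g=\chi_\one+\chi_b-\chi_a .
\]
Each $\cH_i$ has at most three invertible objects, so $g$ generates the invertible defects.

By Proposition \ref{Prop:mod} and Lemma \ref{Lem:inv}, the coefficient of $q^{-1/3}$ in $\chi_{c_2}$ is positive. By \eqref{Eq:S3}, it is also positive in $T_g(-1/\tau)$. Among the three classes of elements of order $3$ in $\M$, this happens only for $3A$. Indeed, by \cite{Bo}, the function $T_{3B}(-1/\tau)$ has no pole and $T_{3C}(-1/\tau)$ begins with $q^{-1/9}$. So $T_g=T_{3A}=q^{-1}+783q+\cdots$. This gives the first two formulas, and in particular
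\begin{equation}\label{Eq:sum}
\chi_\one+\chi_b=q^{-1}+66150q+\cdots,\qquad\chi_a=65367q+\cdots .
\end{equation}

Now let $f$ be the form of weight $0$ built from the $\chi_x$ as in \eqref{Eq:S13}. The sectors $\one$ and $b$ lie in $V^\natural$, so $f(-13)=-1$ and $f(0)=0$. The other polar coefficients of $f$ are $m_n=f(n-13)$. Here $m_n\ge0$ is the dimension of the weight $n/13$ space of the sector $d_n$. Applying \eqref{Eq:res} to $f$ and $\theta$ gives
\[
10m_2+5m_5+6m_6+4m_7+4m_8+m_{11}=6 .
\]
By Proposition \ref{Prop:mod} and Lemma \ref{Lem:inv}, we have $m_8\ge1$. Hence $m_8=1$, $m_{11}=2$, and the other $m_n$ vanish.

By the table, the right-hand side of
\begin{equation}\label{Eq:G}
f=-\frac{E_4w_0+v_7+2v_8+43v_{11}}{\Delta}
\end{equation}
has the same polar part as $f$. The difference of the two sides is a holomorphic form of weight $0$, hence a constant vector. Only its $0$-component can be non-zero, and then \eqref{Eq:S13} forces it to vanish. This proves \eqref{Eq:G}. Its $0$-component is
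\[
\chi_b-\chi_\one=\frac{-1+24q+53440q^2+\cdots}{\Delta}=-q^{-1}+53692q+\cdots .
\]
Together with \eqref{Eq:sum}, this gives $\chi_\one=q^{-1}+6229q+\cdots$ and $\chi_b=59921q+\cdots$.
\end{proof}

\begin{rmk}
The defect category in Theorem \ref{Thm:char} contains an object $\rho$ of dimension $\delta=(3+\sqrt{13})/2$ with $\rho^2=1+\rho+g\rho+g^2\rho$. The fusion algebra acts on the multiplicity spaces of $\one$, $b$ and $a$ through its three irreducible representations, in which $\rho$ has trace $\delta$, $-\delta^{-1}$ and $0$. The McKay--Thompson series of the Haagerup defect is therefore
\[
T_\rho=\delta\chi_\one-\delta^{-1}\chi_b=\frac{3+\sqrt{13}}2\,q^{-1}+\big(99225-26846\sqrt{13}\big)q+\cdots .
\]
\end{rmk}

\end{document}
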